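\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ddbar}{i\partial\bar{\partial}}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\oc}{\omega_{\rm can}}
\newcommand{\dc}{d_{\rm can}}
\newcommand{\owp}{\omega_{\rm WP}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title[The rate of collapsing]{On the rate of collapsing of Calabi-Yau manifolds and K\"ahler-Ricci flows}
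\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exponential rate at which the normalized K\"ahler-Ricci flow collapses to the canonical model, when the canonical bundle is semiample and the Kodaira dimension is intermediate. For large $t$ the Gromov-Hausdorff distance lies between $C^{-1}e^{-t/2}$ and $Ct^3e^{-t/2}$, with no assumption on the singularities of the base or of the fibers. In general the factor $t^3$ cannot be replaced by a constant. The same holds for collapsing Ricci-flat metrics on Calabi-Yau fibrations with smooth base.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the speed at which two families of K\"ahler metrics collapse onto the base of a fibration. In both cases $f:M^m\to N^n$, $0<n<m$, is a surjective holomorphic map with connected fibers from a compact K\"ahler manifold $(M,\omega_M)$ to a normal projective variety. The metric $\omega_N$ is a positive multiple of the Fubini-Study form of a projective embedding of $N$. We let $D\subset N$ consist of the singular points of $N$ and the critical values of $f$, and put $S=f^{-1}(D)$, $N^\circ=N\backslash D$ and $M^\circ=M\backslash S$. The fibers $M_y$, $y\in N^\circ$, are Calabi-Yau.

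\subsection{Calabi-Yau}\label{setupcy}
Here $M$ is projective with trivial canonical bundle, and $\omega(t)$, $t\geq 0$, is the Ricci-flat K\"ahler metric in the class $f^*[\omega_N]+e^{-t}[\omega_M]$. We set $\lambda=0$ and let $\mathcal{M}$ be the Ricci-flat volume form with total mass $\int_N\omega_N^n$. By \cite{ST,To} the equation
\begin{equation}\label{ma}
(\omega_N+\ddbar\vp)^n=e^{\lambda\vp}f_*\mathcal{M}
\end{equation}
has a bounded solution, and $\oc=\omega_N+\ddbar\vp$ is a K\"ahler metric on $N^\circ$. The metrics $\omega(t)$ converge to $f^*\oc$ locally smoothly on $M^\circ$ \cite{HT}. They converge to the completion of $(N^\circ,\oc)$ in the Gromov-Hausdorff sense \cite{STZ}, and Sz\'ekelyhidi \cite{Sz} proved that this completion is homeomorphic to $N$. We denote it by $(N,\dc)$.

\subsection{K\"ahler-Ricci flow}\label{setupkrf}
Here $K_M$ is semiample, $f$ is the Iitaka fibration, and $f^*\omega_N=\ddbar\log\mathcal{M}$ for a smooth volume form $\mathcal{M}$. The metrics $\omega(t)$ solve
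\[
\frac{\de}{\de t}\omega(t)=-\Ric(\omega(t))-\omega(t),\qquad \omega(0)=\omega_M .
\]
We set $\lambda=1$ and define $\oc$ by \eqref{ma}, following Song-Tian \cite{ST}. Again there is locally smooth convergence on $M^\circ$ \cite{HLT}, and the completion $(N,\dc)$ is homeomorphic to $N$ \cite{Sz}.

Song and Tian conjectured that $(M,\omega(t))\to(N,\dc)$ in the Gromov-Hausdorff topology. Li-Tosatti \cite[Theorem 1.3]{LT} proved this when $N$ is smooth and the divisorial part of $D$ has simple normal crossings. Lee-Tosatti-Zhang \cite{LTZ} proved it in general, and Fong-Liu \cite{FL} gave a second proof.

These theorems give no rate of convergence. As far as we know, in the presence of singular fibers, quantitative global information has been available only for special Calabi-Yau fibrations, for instance through the gluing constructions of \cite{GW,CVZ} or the fiber diameter bounds of \cite{Li2}. A smooth fiber has size comparable to $e^{-t/2}$, so the best one can hope for is the exponent $\frac12$.

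\subsection{Our results}
Write $d_t$ for the distance function of $\omega(t)$. Our main theorem says that the exponent $\frac12$ is always achieved, and that $f$ itself is the approximation.

\begin{thm}\label{main}
In the K\"ahler-Ricci flow setup \ref{setupkrf} there is $C$ such that for all $t\geq 1$ and all $x,x'\in M$,
\begin{equation}\label{rate}
\bigl|d_t(x,x')-\dc(f(x),f(x'))\bigr|\leq Ct^3e^{-t/2}.
\end{equation}
In particular $d_{\rm GH}((M,d_t),(N,\dc))\leq Ct^3e^{-t/2}$, and every fiber of $f$, singular or not, has $d_t$-diameter at most $Ct^3e^{-t/2}$.
\end{thm}

\begin{thm}\label{maincy}
In the Calabi-Yau setup \ref{setupcy}, estimate \eqref{rate} holds if $N$ is smooth. More generally, it holds whenever $f^*\vp$ is H\"older continuous on $M$.
\end{thm}

In the flow setup the H\"older continuity of $\vp$ is a theorem of Lee-Tosatti-Zhang \cite[Theorem 3.1]{LTZ}, and it is the only result of that paper that we use. We expect their argument to carry over to Calabi-Yau fibrations with singular base, but we do not prove this.

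The exponent cannot be improved in any example. Let $\theta_y$ be the Ricci-flat K\"ahler metric on $M_y$ in the class $[\omega_M|_{M_y}]$.

\begin{thm}\label{lower}
In either setup there is a dimensional constant $c_n>0$ such that
\[
\liminf_{t\to\infty}\,e^{t/2}\,d_{\rm GH}((M,d_t),(N,\dc))\geq c_n\sup_{y\in N^\circ}\diam(M_y,\theta_y).
\]
\end{thm}

Thus in Theorems \ref{main} and \ref{maincy} we have $d_{\rm GH}=e^{-t/2+O(\log t)}$. For a non-isotrivial elliptic surface the $j$-invariant has a pole, so the flat tori $(M_y,\theta_y)$ have unbounded diameter. The bound $d_{\rm GH}=O(e^{-t/2})$ is therefore false in general. We do not know the best power of $t$ in \eqref{rate}; the metrics of Gross-Wilson \cite{GW} suggest $t^{1/2}$.

The proof does not use the $\mathcal{L}$-geodesics of \cite{LT,LTZ}. In section \ref{sectfib} we bound the Ricci-flat metrics on the fibers by powers of the logarithm of the distance to $D$. From this we show in section \ref{sectpot} that the K\"ahler potentials converge at the rate $t^3e^{-t}$, uniformly on all of $M$. In section \ref{sectheat} we prove that along a K\"ahler-Ricci flow an error $\nu^2$ in the potential, together with an error $\nu$ in the volume form, costs only about $\nu\log(1/\nu)$ in the distance. Section \ref{sectrate} deduces both halves of \eqref{rate} from this one estimate.

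Several ideas come from earlier work. The passage from Green's function bounds on the fibers to positivity of the semi-Ricci-flat form is due to Braun-Choi-Schumacher \cite{BCS}. Our use of Bishop-Gromov on the fibers follows Li-Tosatti \cite{LT2}, who obtained the sharp diameter bound for polarized one-parameter degenerations. The inequality between trace and determinant in section \ref{sectheat} plays a similar role in \cite{TWY} and in the qualitative stability theorem for distances of Guo-Song-Sturm \cite{GSS}. Lipschitz functions on the base are also the starting point of \cite{FL}. The entropy term in the proof of Proposition \ref{key} is modeled on the action estimate of Daneri-Savar\'e \cite{DS}.

\section{The semi-Ricci-flat form near the singular fibers}\label{sectfib}

\subsection{Notation and known results}
Put $k=m-n$, $\ve=e^{-t}$ and $V_0=\int_{M_y}\omega_M^k$. Let $d_N$ be the length metric of $\omega_N$. We omit $f^*$ in front of functions. We identify a real $(1,1)$-form $\omega$ with the symmetric tensor $\omega(\cdot,J\cdot)$, so that $|\nabla u|\leq 1$ if and only if $2i\de u\wedge\db u\leq\omega$. We write $\Delta_\omega=\tr_\omega\ddbar$. Constants $C$ depend only on the fixed data.

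Let $\theta=\omega_M+\ddbar\rho$ be the smooth form on $M^\circ$ determined by
\begin{equation}\label{norm}
\theta|_{M_y}=\theta_y,\qquad \int_{M_y}\rho\sum_{j=0}^k\theta^j\wedge\omega_M^{k-j}=0,
\end{equation}
and let $\mu_y=\theta_y^k/V_0$. The volume form $\cV=\binom{m}{n}f^*\oc^n\wedge\theta^k$ is a constant multiple of $e^{\lambda\vp}\mathcal{M}$, so it is comparable to $\omega_M^m$. We can write
\begin{equation}\label{defpsi}
\omega(t)=(1-\lambda\ve)f^*\oc+\ve\omega_M+\ddbar\psi,
\end{equation}
where $\psi+(1-\lambda\ve)\vp$ is smooth on $M$ and
\begin{equation}\label{eq}
\log\frac{\omega(t)^m}{\ve^k\cV}=
\begin{cases}\dot\psi+\psi&\text{if }\lambda=1,\\ O(\ve)&\text{if }\lambda=0.\end{cases}
\end{equation}
When $\lambda=0$ we normalize $\psi$ by $\int_M\psi\,\cV=0$. We use the following facts.

\begin{itemize}
\item[(A)] The scalar curvature of $\omega(t)$, $\psi$ and $\lambda\dot\psi$ are uniformly bounded, and $\omega(t)\geq C^{-1}f^*\omega_N$ \cite{ST2,To}. In particular $\omega(t)^m$ is comparable to $\ve^k\omega_M^m$.
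\item[(B)] We have $\diam(M,\omega(t))\leq C$ \cite{JS,GPSS}. There is $p>1$ such that $(\fint|u|^{2p})^{1/p}\leq C\fint(|\nabla u|^2+u^2)$ on $(M,\omega(t))$, uniformly in $t$ \cite[Theorem 2.1]{GPSS2}.
\item[(C)] $|\omega(t)-f^*\oc-\ve\theta|_{\omega(t)}\to0$ locally uniformly on $M^\circ$ \cite{TWY} (see also \cite{HT,HLT}). With (A) this gives $\oc\geq C^{-1}\omega_N$.
\item[(D)] $(N,\dc,\oc^n)$ is a compact $\mathrm{RCD}(-C,2n)$ space \cite{Sz}.
\item[(E)] $f^*\vp\in C^\alpha(M)$ for some $\alpha>0$. This is \cite[Theorem 3.1]{LTZ} if $\lambda=1$. If $\lambda=0$ it is the hypothesis of Theorem \ref{maincy}. It follows from \cite{Ko2} when $N$ is smooth, since the density in \eqref{ma} is in $L^{p'}$ for some $p'>1$ \cite{ST}.
\item[(F)] On a compact Ricci-flat manifold of diameter $d$, if $\Delta w\geq -a$ with $a\geq0$, then $\sup w\leq\fint w+Cad^2$ with $C$ dimensional. This is the lower bound for the Green's function \cite[Theorem 3.2]{BM}.
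\end{itemize}

\subsection{An oscillation bound}
For $y\in N^\circ$ put $\ell_0(y)=1+\max(0,-\log d_N(y,D))$, with $\ell_0=1$ if $D$ is empty. The function $\mathcal{J}=f^*\omega_N^n\wedge\omega_M^k/\omega_M^m$ is locally comparable to the sum of the squared moduli of the $n\times n$ minors of $df$. These have no common zero in $M^\circ$, so the \L ojasiewicz inequality gives $\mathcal{J}\geq e^{-C\ell_0}$. The measure $\mu_y$ is a constant multiple of $\mathcal{J}^{-1}(\mathcal{M}/\omega_M^m)\,\omega_M^k|_{M_y}$. By the implicit function theorem and by lifting paths, if $C$ is large then $r_y=e^{-C\ell_0(y)}$ has the following properties.
\begin{itemize}
\item[(G1)] $(M_y,\omega_M)$ has curvature bounded by $(10r_y)^{-2}$ and injectivity radius at least $10r_y$. The density of $\mu_y$ varies by at most a factor $2$ on each geodesic ball $B_{r_y}(x)\subset M_y$.
\item[(G2)] If $d_N(y,y')\leq r_y$, then $\ell_0(y')\leq\ell_0(y)+1$, and each point of $M_y$ is within $\omega_M$-distance $r_y^{-1}d_N(y,y')$ of $M_{y'}$.
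\end{itemize}

\begin{lem}\label{osc}
Let $y\in N^\circ$. Let $\sigma$ be a smooth closed semipositive $(1,1)$-form on $M_y$ with $\int_{M_y}\sigma\wedge\omega_M^{k-1}\leq1$, and let $u$ be a Lipschitz function on $M_y$ with $i\de u\wedge\db u\leq\sigma$. Then for each $0<r\leq r_y$ there is $b\in\mathbb{R}$ such that
\[
\fint_{B_r(x)}|u-b|\,\omega_M^k\leq C\log(1/r)\quad\text{for all }x\in M_y.
\]
\end{lem}
\begin{proof}
Choose $r_1>0$ such that each point of $M$ is the center of a coordinate ball of radius $2r_1$ on which $\omega_M$ is uniformly equivalent to the Euclidean metric. We may assume that $r_y\ll r_1$. Fix $x\in M_y$, and for $s\leq r_1$ let $X_s$ be the part of $M_y$ in the coordinate ball of radius $s$ about $x$. The closed positive currents $[M_y]$ and $\sigma\wedge[M_y]$ on $M$ have bounded mass. So Lelong's monotonicity gives $\Vol(X_s)\leq Cs^{2k}$ and $\int_{X_s}|\nabla u|^2\leq Cs^{2k-2}$, and hence
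\begin{equation}\label{morrey}
\int_{X_s}|\nabla u|\leq Cs^{2k-1}.
\end{equation}
Let $a(x)$ be the average of $u$ on $B_r(x)\subset X_{Cr}$. By \eqref{morrey} and the Poincar\'e inequality on $B_r(x)$ we have $\fint_{B_r(x)}|u-a(x)|\leq C$. It remains to bound the oscillation of $a$.

For large $\Lambda$ put $v=(1-|u-a(x)|/\Lambda)_+$, so that $\int_{X_{Cr}}v\geq C^{-1}r^{2k}$. Complex submanifolds of $\mathbb{C}^m$ are minimal, so in the Euclidean metric the monotonicity formula \cite[\S 18]{Si} gives
\[
\frac{d}{ds}\left(s^{-2k}\int_{X_s}v\right)\geq-s^{-2k}\int_{X_s}|\nabla v|\geq-\frac{C}{\Lambda s}.
\]
Integrate from $Cr$ to $r_1$, and take $\Lambda=C'\log(1/r)$ with $C'$ large. We find that $\{|u-a(x)|<\Lambda\}$ has volume at least $C^{-1}$, for every $x\in M_y$.

Since $a$ is continuous and $M_y$ is connected, $a(M_y)$ is an interval. If its length is at least $2j\Lambda$, we obtain $j$ disjoint subsets of $M_y$ of volume at least $C^{-1}$. The volume of $M_y$ is fixed, so $j\leq C$.
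\end{proof}

\subsection{The Ricci-flat fibers}
Let $\mathcal{F}=f_*\mathcal{M}/\omega_N^n$. Since $\mathcal{J}\leq C$, we have $\mathcal{F}\geq C^{-1}$. The Weil-Petersson form is
\begin{equation}\label{wp}
\owp=\lambda\omega_N+\Ric(\omega_N)-\ddbar\log\mathcal{F}\geq0
\end{equation}
(see \cite{ST,To}). We also use the closed semipositive form $\beta=V_0^{-1}f_*(\omega_M^{k+1})$ on $N^\circ$.

\begin{prop}\label{fiber}
We have $\diam(M_y,\theta_y)\leq C\ell_0(y)$ for $y\in N^\circ$, and on $M^\circ$
\[
|\rho|\leq C\ell_0^2,\qquad \theta+C\ell_0^2f^*\owp\geq0 .
\]
\end{prop}
\begin{proof}
We apply Lemma \ref{osc} with $r=r_y$. By (G1) and a covering argument, its conclusion implies $\int|u-b|\,d\mu_y\leq C\ell_0$.

First let $d$ be the $\theta_y$-distance from a point $x_0$, and take $\sigma=\theta_y/V_0$. We obtain $b$ and $w=C\ell_0$ with $\int|d-b|\,d\mu_y\leq w/2$. So the annulus $\{|d-b|\leq w\}$ has measure at least $\frac12$. If $b>w$, Bishop-Gromov gives $\frac12\leq1-(\frac{b-w}{b+w})^{2k}$. Thus $b\leq Cw$ in any case, and $\int d\,d\mu_y\leq C\ell_0$. As $x_0$ is arbitrary, the diameter bound follows.

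Next let $\Lambda=\osc_{M_y}\rho$ and $\rho'=\rho-\inf_{M_y}\rho$. On $M_y$,
\[
\Lambda\omega_M+\tfrac12\ddbar(\rho'^2)=i\de\rho\wedge\db\rho+\rho'\theta_y+(\Lambda-\rho')\omega_M\geq i\de\rho\wedge\db\rho,
\]
and the left side has mass $\Lambda V_0$. So there is $b$ such that the averages of $|\rho-b|$ on all balls $B_{r_y}(x)$, and its $\mu_y$-average, are at most $C\sqrt\Lambda\,\ell_0$. On $M_y$ we have $\Delta_{\omega_M}\rho\geq-k$, so the mean value inequality gives $\sup\rho\leq b+C\sqrt\Lambda\,\ell_0+C$. We also have $\Delta_{\theta_y}\rho\leq k$, so (F) gives $\inf\rho\geq b-C\sqrt\Lambda\,\ell_0-C\ell_0^2$. Hence $\Lambda\leq C\ell_0^2$, and $|\rho|\leq\Lambda$ by \eqref{norm}.

For the last claim let $w\in T_y^{1,0}N$, let $w^H$ be its lift which is $\theta$-orthogonal to the fiber, and put $c=\theta(w^H,\overline{w^H})$. Since $\mu_y$ is the quotient of $\mathcal{M}$ by $f_*\mathcal{M}$, the curvature that $\theta$ induces on $K_{M/N}$ is $f^*\owp$. Schumacher's formula \cite{Sc,BCS} then reads
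\[
\Delta_{\theta_y}c=\owp(w,\bar w)-|\db w^H|^2\leq\owp(w,\bar w).
\]
By \eqref{norm} we have $f_*(\theta^{k+1})=f_*(\omega_M^{k+1})$, so $\int c\,d\mu_y=\frac{1}{k+1}\beta(w,\bar w)\geq0$. Now (F) gives $c\geq-C\ell_0^2\,\owp(w,\bar w)$, which is the claim.
\end{proof}

\subsection{A semipositive replacement}
\begin{lem}\label{weight}
There are a smooth function $\ell\geq\ell_0$ on $N^\circ$ and a constant $C_0$ such that
\[
\Theta:=C_0\omega_N-\ddbar\ell\geq\owp+\beta .
\]
The function $-f^*\ell$ extends to a $C_0f^*\omega_N$-psh function on $M$. After decreasing the exponent $\alpha$ in (E), we have $\int_Me^{2\alpha\ell}\omega_M^m<\infty$.
\end{lem}
\begin{proof}
We take $\ell=C-w_1-w_2-w_3$, where the $w_i$ are smooth on $N^\circ$ and bounded above.

Let $w_1=\log\sum|s_j|^2$, where the $s_j$ are sections of a power of $\mathcal{O}_N(1)$ that cut out $D$. Then $w_1\leq C-\ell_0$ and $\ddbar w_1\geq-C\omega_N$.

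Let $w_2=-\log\mathcal{F}$. We have $\Ric(\omega_N)\leq C\omega_N$, because bisectional curvature decreases in submanifolds. So \eqref{wp} gives $\owp\leq C\omega_N+\ddbar w_2$.

Let $\pi:\tilde N\to N$ be a projective resolution which is an isomorphism over $N^\circ$. It carries a K\"ahler metric which on $N^\circ$ equals $C\omega_N+\ddbar w'$, where $w'$ is a positive combination of logarithms of norms of defining sections of the exceptional divisors. Resolving $M\dashrightarrow\tilde N$ shows that $\beta$ extends to a closed positive current on $\tilde N$. This current is a smooth form plus $\ddbar w''$, with $w''$ quasi-psh. So $\beta\leq C\omega_N+\ddbar w_3$ with $w_3=w''+Cw'$.

Finally $-f^*\ell$ is bounded above, so it extends across $S$, and Skoda's theorem gives the integrability.
\end{proof}

The sets $\{\ell\leq L\}$ are compact in $N^\circ$. We use the same notation for their preimages in $M$.

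\begin{lem}\label{thetaL}
For every $L\geq2$ there is a smooth semipositive form on $M^\circ$,
\[
\theta_L=\omega_M+b_Lf^*\oc+\ddbar\rho_L,\qquad 0\leq b_L\leq CL^2,\quad|\rho_L|\leq CL^3,
\]
which is positive on every fiber, and which on $\{\ell\leq L\}$ differs from $\theta$ by a form pulled back from the base.
\end{lem}
\begin{proof}
By Proposition \ref{fiber} we can choose $A=CL^2\geq1$ so that $|\rho|\leq A$ and $\theta+Af^*\Theta\geq0$ on $\{\ell\leq4L\}$. On this set let $\tilde\rho$ be a regularized maximum of $\rho-A\ell$ and $-2AL$, equal to the maximum when these differ by at least $1$. Then $\tilde\rho=\rho-A\ell$ on $\{\ell\leq L\}$ and $\tilde\rho=-2AL$ on $\{3L\leq\ell\leq4L\}$. Extend $\tilde\rho$ to $M$ by this constant. The form $\theta_L=\omega_M+C_0Af^*\omega_N+\ddbar\tilde\rho$ dominates at each point a convex combination of $\theta+Af^*\Theta$ and $\omega_M$, and equals $\theta+Af^*\Theta$ on $\{\ell\leq L\}$. Take $b_L=C_0A$ and $\rho_L=\tilde\rho-b_L\vp$.
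\end{proof}

\section{Decay of the potentials}\label{sectpot}

\begin{prop}\label{pot}
For $t\geq1$ we have $\sup_M|\psi|\leq Ct^3e^{-t}$.
\end{prop}

We fix a large constant $K$, depending only on $m$, $\alpha$ and $p$. To prove the estimate at a large time $T$ we put $L=KT$ and work with $t\leq T$. The two constructions below are used again in section \ref{sectrate}.

\subsection{The lower bound}
Choose a smooth function $F_L$ on $M$ with $1\leq F_L\leq e^{\alpha\ell}$, and with $F_L\geq e^{\alpha(L-1)}$ on $\{\ell\geq L\}$. It is bounded in $L^2$ by Lemma \ref{weight}. By \cite{Ya,Ko} there is a K\"ahler metric $\omega_\phi=\omega_M+\ddbar\phi$ with $\omega_\phi^m\geq C^{-1}F_L\omega_M^m$ and $|\phi|\leq C$. For $3\log L\leq t\leq T$ define
\begin{equation}\label{sub}
\begin{split}
\underline{\omega}(t)&=a(t)f^*\oc+\ve(1-\ve)\theta_L+\ve^2\omega_\phi\\
&=(1-\lambda\ve)f^*\oc+\ve\omega_M+\ddbar\underline{\psi},
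\end{split}
\end{equation}
where $a=1-\lambda\ve-b_L\ve(1-\ve)$ and $\underline\psi=\ve\rho_L+\ve^2(\phi-\rho_L)$. Since $\ve L^3\leq1$, we have
\[
a=1+O(L^2\ve),\qquad|\underline\psi|+|\de_t\underline\psi|\leq CL^3\ve,\qquad|(\de_t+1)\underline\psi|\leq C\ve.
\]
All three terms in the first line of \eqref{sub} are semipositive. On $\{\ell\leq L\}$ the first two give
\begin{equation}\label{subvol}
\underline\omega^m\geq(1-CL^2\ve)\,\ve^k\cV.
\end{equation}
On $\{\ell\geq L\}$ the third gives $\underline\omega^m\geq C^{-1}\ve^{2m}e^{\alpha L}\cV$. So \eqref{subvol} holds on all of $M^\circ$, provided $\alpha K>2m$.

The bounded function $w=\psi-\underline\psi$ therefore satisfies, on $M^\circ$,
\[
\Delta_{\omega(t)}w=m-\tr_{\omega(t)}\underline\omega\leq\log\frac{\omega(t)^m}{\underline\omega^m}\leq\log\frac{\omega(t)^m}{\ve^k\cV}+CL^2\ve .
\]
If $\lambda=1$, this gives $(\de_t-\Delta_{\omega(t)})(e^tw+CL^2t)\geq0$. The minimum principle applies on $M^\circ$: by (A) we have $\Delta_{\omega(t)}\ell\leq C$, so we may add a small multiple of $\ell+Ct$. At the initial time $t=3\log L$ we have $|e^tw|\leq CL^3$. Hence $e^Tw(T)\geq-CL^3$.

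If $\lambda=0$, then $\Delta_{\omega(T)}w\leq CL^2\ve$. This extends across $S$ since $w$ is bounded. By (B), (F) and the normalization of $\psi$ we get $w\geq-CL^3\ve$. In both cases
\begin{equation}\label{low}
\psi(T)\geq-CT^3e^{-T}.
\end{equation}

\subsection{Averaging over the fibers}
For a function $u$ on $M^\circ$ write $\bar u=V_0^{-1}f_*(u\,\theta_L^k)$. On $\{\ell\leq L\}$ this is the $\mu_y$-average.

\begin{lem}\label{average}
The form $\chi_t=V_0^{-1}f_*(\omega(t)\wedge\theta_L^k)$ is a K\"ahler metric on $N^\circ$ with the following properties.
\begin{enumerate}
\item $\chi_t=(1-\lambda\ve+kb_L\ve)\oc+\ve\beta+\ddbar(\bar\psi+\ve e_L)$, where $e_L$ is independent of $t$ and $|e_L|\leq CL^3$.
\item At $y\in\{\ell\leq L\}$ we have $\displaystyle\log\frac{\chi_t^n}{\oc^n}\geq\int_{M_y}\log\frac{\omega(t)^m}{\ve^k\cV}\,d\mu_y$.
\item If $u$ is $1$-Lipschitz for $\omega(t)$, then $2i\de\bar u\wedge\db\bar u\leq\chi_t$.
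\end{enumerate}
\end{lem}
\begin{proof}
Put $\theta'=\omega_M+\ddbar\rho_L$, which agrees with $\theta_L$ on the fibers. Then
\[
f_*(\omega_M\wedge\theta_L^k)=kb_LV_0\,\oc+f_*(\omega_M^{k+1})+\ddbar f_*\Bigl(\rho_L\sum_{j=0}^{k-1}\theta'^j\wedge\omega_M^{k-j}\Bigr).
\]
Together with \eqref{defpsi} this gives (1).

Split $TM^\circ$ into the vertical space and its $\theta_L$-orthogonal complement. Let $\omega^V$ and $\omega^H$ be the diagonal blocks of $\omega(t)$, and regard $\omega^H$ as a Hermitian form on $T_yN$ that depends on the point of $M_y$. The form $\theta_L$ is block diagonal and semipositive, so
\begin{equation}\label{horiz}
\chi_t\geq\frac{1}{V_0}\int_{M_y}\omega^H\,\theta_L^k>0 .
\end{equation}
The determinant of a positive matrix is at most the product of the determinants of its diagonal blocks. So on $\{\ell\leq L\}$,
\[
\frac{\omega(t)^m}{\ve^k\cV}\leq\frac{(\omega^H)^n}{\oc^n}\cdot\frac{(\omega^V)^k}{\ve^k\theta_y^k}.
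\]
The last factor has $\mu_y$-average $1$. Take logarithms and average. Then (2) follows from \eqref{horiz} and the concavity of $\log$ and $\log\det$.

Since $\theta_L$ is closed, $\de\bar u(w)=V_0^{-1}\int_{M_y}\de u(w^H)\,\theta_L^k$, where $w^H$ is the horizontal lift of $w$. So (3) follows from Cauchy-Schwarz and \eqref{horiz}.
\end{proof}

\subsection{The upper bound}
Let $0\leq t\leq T$ and $s(t)=\sup_M\psi$. We first claim that
\begin{equation}\label{supgood}
s(t)\leq\sup_{\{\ell\leq L/2\}}\bar\psi+CL^2\ve .
\end{equation}
Take a coordinate ball of radius $r=e^{-T/\alpha}$ centered at a maximum point of $\psi$. The function $\psi+(1-\lambda\ve)\vp$ is $C\omega_M$-psh. By the mean value inequality and (E), the average of $s-\psi$ on this ball is at most $Cr^\alpha\leq C\ve$. The set $\{\ell>L/2\}$ has volume at most $Ce^{-\alpha L}$, which is less than half of the volume of the ball since $K$ is large. So $s-\psi\leq C\ve$ at some point of $\{\ell\leq L/2\}$. On the fiber $M_y$ through this point, $\psi/\ve-\rho$ is $\theta_y$-psh. By (F) and Proposition \ref{fiber} we get $\sup_{M_y}\psi\leq\bar\psi(y)+CL^2\ve$, and \eqref{supgood} follows.

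On the compact set $\{\ell\leq L\}\subset N^\circ$ consider
\[
F=\bar\psi+\ve e_L-A_1L^2\ve\,\ell .
\]
By \eqref{supgood}, and since $\bar\psi\leq s$, there is $C$ independent of $A_1$ such that
\[
\max F\geq s-(C+\tfrac12A_1)L^3\ve,\qquad F\leq s+(C-A_1)L^3\ve\ \text{ on }\{\ell=L\}.
\]
Fix $A_1$ so large that $F\leq\max F-L^3\ve$ on $\{\ell=L\}$. Using Lemma \ref{average}, $\Theta\geq\beta$ and $\oc\geq C^{-1}\omega_N$, we obtain
\[
\Delta_{\oc}F\geq\tr_{\oc}\chi_t-n-CL^2\ve\geq\int_{M_y}\log\frac{\omega(t)^m}{\ve^k\cV}\,d\mu_y-CL^2\ve .
\]

If $\lambda=1$, the integral equals $(\de_t+1)F$. Thus $e^tF-CL^2t$ is a subsolution of the heat equation whose spatial maximum is never attained on the boundary. At $t=0$ it is at most $CL^3$. Hence $F(T)\leq CL^3e^{-T}$.

If $\lambda=0$, take $t=T$, so that $\Delta_{\oc}F\geq-CL^2\ve$. Fix a smooth function $h$ of average $1$, supported in a compact set $N_0\subset N^\circ$. By (D) the equation $\Delta_{\oc}\phi_0=1-h$ has a bounded solution, which is smooth on $N^\circ$. For a suitable $C'$, the function $F+C'L^2\ve\phi_0$ is strictly subharmonic outside $N_0$. For $L$ large its maximum is not on the boundary, so it is attained in $N_0$. By \eqref{low} and the normalization, $\int_M|\psi|\cV\leq CL^3\ve$. So $F$ has $L^1$ norm at most $CL^3\ve$ on a fixed neighborhood of $N_0$, and the local mean value inequality gives $F\leq CL^3\ve$ on $N_0$. Hence $F\leq CL^3\ve$ everywhere.

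In both cases $s(T)\leq\max F+CL^3e^{-T}\leq CT^3e^{-T}$. Together with \eqref{low}, this proves Proposition \ref{pot}.\qed

\begin{cor}\label{cons}
For $t\geq1$ and $y\in N^\circ$ we have
\begin{gather}
\left|\log\frac{\omega(t)^m}{\ve^k\cV}\right|+\lambda|\dot\psi|\leq Ct^{3/2}e^{-t/2},\label{vol}\\
e^{-Ct^3}\omega_M\leq\omega(t)\leq e^{Ct^3}\omega_M,\label{equiv}\\
\diam(M_y,\omega(t)|_{M_y})\leq C(t^3+\ell_0(y))\,e^{-t/2}.\label{fibdiam}
\end{gather}
\end{cor}
\begin{proof}
If $\lambda=1$, differentiating \eqref{eq} gives $\ddot\psi+\dot\psi=-\tr_{\omega(t)}\Ric(\omega(t))-n$. So $\ddot\psi$ is bounded by (A), and \eqref{vol} follows from Proposition \ref{pot} by interpolation in $t$. If $\lambda=0$, it is contained in \eqref{eq}.

Let $P=\tr_{\omega(t)}\omega_M$ and $\Box=\lambda\de_t-\Delta_{\omega(t)}$. The Chern-Lu inequality gives $\Box\log P\leq CP+1$, and \eqref{defpsi} gives $\Box\psi\geq\ve P-C$ on $M^\circ$. For $A$ large we get
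\[
\Box\bigl(\log P-Ae^t\psi-\kappa\ell\bigr)\leq-P+Ce^t,\qquad 0<\kappa\leq1.
\]
At a maximum we thus have $P\leq Ce^t$, unless it occurs at the initial time of the flow. Since $e^t|\psi|\leq C(1+t)^3$, letting $\kappa\to0$ gives $\log P\leq Ct^3$. With the volume form bound in (A), this proves \eqref{equiv}.

For \eqref{fibdiam}, let $u$ be $(2/\ve V_0)^{1/2}$ times a distance function of $(M_y,\omega(t)|_{M_y})$, and let $\sigma=\omega(t)|_{M_y}/(\ve V_0)$. By \eqref{equiv}, the Lipschitz constant of $u$ for $\omega_M$ is at most $e^{Ct^3}$. Lemma \ref{osc} with $r=\min(r_y,e^{-Ct^3})$ then gives $\osc u\leq C(t^3+\ell_0(y))$.
\end{proof}

\section{From potentials to distances}\label{sectheat}

In this section $0<\nu\leq\frac18$, and $g(s)$, $-2\nu\leq s\leq0$, is a solution of $\de_sg=-2\Ric$ on $M$ which is K\"ahler for the given complex structure. A static Ricci-flat metric is allowed. We assume that $|R|\leq A$, that $\diam(M,g(0))\leq A$, and that the Sobolev inequality in (B) holds with constant $A$ for all $s$, where $A\geq1$. Constants now depend only on $m,p,A$. Laplacians, traces and determinants are the Riemannian ones.

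\subsection{The conjugate heat kernel}
Let $V=\Vol(M,g(0))$ and $\tau=-s$. Let $\cK=\cK(z,0;\cdot,-\tau)$ be the conjugate heat kernel based at $(z,0)$, so that $\de_\tau\cK=\Delta\cK-R\cK$. We write
\[
\av{F}=\av{F}_{z,\tau}=\int_MF(\cdot,-\tau)\,\cK\,dg_{-\tau},\qquad\mathcal{H}(z,\tau)=\av{\log(V\cK)}.
\]
Then $\av{1}=1$ and
\begin{equation}\label{duh}
\de_\tau\av{F}=\av{\Delta F-\de_sF}.
\end{equation}

\begin{lem}\label{heat}
With $q=p/(p-1)$ we have
\begin{equation}\label{kernel}
V\int_M\cK^2dg_{-\tau}\leq C\tau^{-q},\qquad\av{|\nabla\log\cK|^2}+|\de_\tau\mathcal{H}|\leq\frac C\tau,\qquad|\mathcal{H}|\leq C\log\frac1\tau .
\end{equation}
For each unit vector $e\in(T_zM,g(0))$ there is a smooth vector field $\xi$ on $M\times(0,2\nu]$ such that, for every function $\phi\in W^{1,2}(M)$,
\begin{equation}\label{xi}
\de_e\av{\phi}_{z,\tau}=\av{\nabla\phi\cdot\xi}_{z,\tau},\qquad|\xi|\leq1,\qquad\int_0^{2\nu}\av{|\nabla\xi|^2}\,d\tau\leq\frac12 .
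\end{equation}
Here $\de_e$ is the derivative in the base point $z$.
\end{lem}
\begin{proof}
The first bound is Nash's argument. For $Y=V\int\cK^2$ we have $Y'\leq-2V\int|\nabla\cK|^2+AY$. The Sobolev and H\"older inequalities, with $\int\cK=1$, give $Y^{1+1/q}\leq C(V\int|\nabla\cK|^2+Y)$. Hence $Y\leq C\tau^{-q}$, and the bound on $\mathcal{H}$ follows from Jensen's inequality. Perelman's monotonicity gives $\av{|\nabla\log\cK|^2+R}\leq m/\tau$ (see \cite[\S1]{Pe}, \cite[\S5]{Ba}). Also $\de_\tau\mathcal{H}=-\av{|\nabla\log\cK|^2+R}$. This proves \eqref{kernel}.

The differential of a solution of the heat equation solves $\de_s\eta=\Delta\eta-\Ric(\eta)$. Any $1$-form $\eta$ solving this system satisfies $(\de_s-\Delta)|\eta|^2=-2|\nabla\eta|^2$. So $|\eta|$ is a subsolution, and $|\eta(z,0)|\leq\av{|\eta|}_{z,\tau}$. Write the fundamental solution of the adjoint system, with initial value $e$ at $(z,0)$, as $\cK\xi$. Then $\eta(z,0)(e)=\av{\eta(\xi)}_{z,\tau}$ for arbitrary data $\eta(\cdot,-\tau)$. This gives the first two claims in \eqref{xi}. The adjoint system reads
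\[
\de_\tau\xi=\Delta\xi+2\nabla_{\nabla\log\cK}\xi-\Ric(\xi).
\]
Therefore $\de_\tau\av{|\xi|^2}=-2\av{|\nabla\xi|^2}$, which gives the last claim.
\end{proof}

\subsection{The distance estimate}
\begin{prop}\label{key}
Let $0<\tau_0\leq\nu^2$, let $Z\subset M$ be measurable, and let $u$ be a bounded locally Lipschitz function on $M^\circ$. Suppose that on $M^\circ\times[-2\nu,0]$ we have a smooth function $\Psi$ and smooth $(1,1)$-forms $E\geq0$ of finite mass, such that $G=g+\ddbar\Psi+E$ is positive definite. Suppose also that, for all $z\in M$:
\begin{enumerate}
\item[(a)] $du\otimes du\leq G$, $\ |\Psi|\leq A\nu^2$ and $|\de_s\Psi|\leq A\nu$;
\item[(b)] $\det_gG\geq1-A\nu$ outside $Z$, and $\av{1_Z}_{z,\tau}\leq A\nu$ for $\tau\geq\nu^2$;
\item[(c)] $\int_{\tau_0}^{2\nu}\av{\tr E}_{z,\tau}\,d\tau\leq A\nu^2$.
\end{enumerate}
If $\nu$ is small in terms of $A$, then $U(z,\tau)=\av{u}_{z,\tau}$ satisfies, for all $x,x'\in M$,
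\[
|U(x',\tau_0)-U(x,\tau_0)|\leq d_{g(0)}(x,x')+C\nu\log\frac1\nu+C\nu\Bigl(\log\frac{1}{\tau_0}\Bigr)^{1/2}.
\]
\end{prop}
\begin{proof}
The set $S$ causes no trouble when we integrate by parts. Indeed, there are cutoff functions $\chi_j\to1$, compactly supported in $M^\circ$, with $\int|\nabla\chi_j|^2\to0$. The function $\Psi$ is bounded and $\Delta\Psi\geq-2m-\tr E$, where the right side is integrable. Testing against $\chi_j^2(\Psi-\inf\Psi)$ and then against $\chi_j^2$ gives $\nabla\Psi\in L^2$ and $\Delta\Psi\in L^1$. Hence $G\in L^1$ and $u\in W^{1,2}(M)$, and the terms containing $\nabla\chi_j$ tend to zero in all the computations below.

Put $h=G-g$ and $Q=\min(|h|,|h|^2)$, where $|h|$ is the operator norm.

\smallskip
{\bf Step 1: integral bounds for $h$.} We have $\tr h=\Delta\Psi+\tr E$. By \eqref{duh}, (a) and (c),
\begin{equation}\label{trace}
\int_I\av{\tr h}\,d\tau\leq C\nu^2\quad\text{for every interval }I\subset[\tau_0,2\nu].
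\end{equation}
For $a>-1$ we have $a-\log(1+a)\geq C^{-1}\min(|a|,a^2)$. Apply this to the eigenvalues of $h$ outside $Z$, and use $|h|\leq\tr h+C$ on $Z$. This gives
\begin{equation}\label{quad}
0\leq C^{-1}Q\leq\tr h+C\nu+C1_Z,\qquad\text{hence}\qquad\int_{\nu^2}^{2\nu}\av{Q}\,d\tau\leq C\nu^2 .
\end{equation}
In particular $\Delta\Psi\geq-\tr E-C\nu-C1_Z$. So $\Psi_1=\Psi+A\nu^2\in[0,2A\nu^2]$ satisfies
\[
2|\nabla\Psi|^2\leq\Delta(\Psi_1^2)+C\nu^2(\tr E+\nu+1_Z).
\]
Using \eqref{duh} for $\Psi_1^2$, we obtain
\begin{equation}\label{grad}
\int_{\nu^2}^{2\nu}\av{|\nabla\Psi|^2}\,d\tau\leq C\nu^4 .
\end{equation}

Now let $\xi$ be as in Lemma \ref{heat}. Since $g$ is K\"ahler,
\[
h(\xi,\xi)=\tfrac12\nabla^2\Psi(\xi,\xi)+\tfrac12\nabla^2\Psi(J\xi,J\xi)+E(\xi,\xi),
\]
and one integration by parts gives
\[
\av{h(\xi,\xi)}\leq C\av{|\nabla\Psi|(|\nabla\xi|+|\nabla\log\cK|)}+\av{\tr E}.
\]
By Cauchy-Schwarz, \eqref{kernel}, \eqref{xi}, \eqref{grad} and (c),
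\begin{equation}\label{linear}
\int_\tau^{2\tau}\av{h(\xi,\xi)}\,d\tau'\leq C\nu^2\qquad\text{for }\nu^2\leq\tau\leq\nu .
\end{equation}

\smallskip
{\bf Step 2: a pointwise inequality.} We claim that
\begin{equation}\label{point}
\nabla u\cdot\xi+\tfrac18|\nabla u-\xi|^2\leq1+\tfrac12h(\xi,\xi)+CQ .
\end{equation}
If $|h|\geq\frac12$, this follows from $|\nabla u|^2\leq1+|h|$ and $|\xi|\leq1$. If $|h|\leq\frac12$, let $X$ be the gradient of $u$ with respect to $G$. Then $G(X,X)\leq1$ by (a), and $|X-\nabla u|\leq2|h|$. Moreover
\[
\nabla u\cdot\xi=\tfrac12\bigl(G(X,X)+G(\xi,\xi)-G(X-\xi,X-\xi)\bigr)\leq1+\tfrac12h(\xi,\xi)-\tfrac14|X-\xi|^2 ,
\]
and \eqref{point} follows.

\smallskip
{\bf Step 3: moving along a geodesic.} Let $\gamma:[0,d]\to M$ be a unit speed minimizing geodesic of $g(0)$ from $x$ to $x'$. Put
\[
\tau(r)=\nu^2+A^{-1}\nu\min(r,d-r)\in[\nu^2,\nu].
\]
For $a\in[1,2]$, let $U_a(r)$ and $\mathcal{H}_a(r)$ be the values of $U$ and $\mathcal{H}$ at $(\gamma(r),a\tau(r))$. Let $b=a\tau'(r)$. It is constant on each half of $[0,d]$, and $|b|\leq2\nu$. Let $\xi$ be the vector field associated to $e=\gamma'(r)$.

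We have $\de_\tau U=-\av{\nabla u\cdot\nabla\log\cK}$. Applying \eqref{xi} to $\phi=\log\cK$, with the base point inside $\phi$ frozen, gives $\de_e\mathcal{H}=\av{\xi\cdot\nabla\log\cK}$. Therefore
\[
\begin{split}
U_a'+b\,\mathcal{H}_a'&=\av{\nabla u\cdot\xi}-b\av{(\nabla u-\xi)\cdot\nabla\log\cK}+b^2\de_\tau\mathcal{H}\\
&\leq1+\av{\tfrac12h(\xi,\xi)+CQ}+\frac{C\nu^2}{\tau(r)},
\end{split}
\]
by \eqref{kernel} and \eqref{point}. Average over $a\in[1,2]$. By \eqref{quad} and \eqref{linear}, the right side becomes at most $1+C\nu^2/\tau(r)$. Now integrate in $r$. We have $\int_0^d\nu^2\tau(r)^{-1}dr\leq C\nu\log\frac1\nu$. Since $b$ is constant on each half, \eqref{kernel} gives $|\int_0^db\,\mathcal{H}_a'\,dr|\leq C\nu\log\frac1\nu$. Thus
\begin{equation}\label{mid}
\int_1^2\bigl(U(x',a\nu^2)-U(x,a\nu^2)\bigr)da\leq d+C\nu\log\frac1\nu .
\end{equation}

\smallskip
{\bf Step 4: the endpoints.} We have $|\nabla u|^2\leq2m+\tr h$. So for $\tau_0\leq\tau\leq2\nu^2$, \eqref{kernel} and \eqref{trace} give
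\[
|U(z,\tau)-U(z,\tau_0)|\leq\Bigl(\int_{\tau_0}^{\tau}\av{|\nabla u|^2}\,d\tau'\Bigr)^{\frac12}\Bigl(\int_{\tau_0}^{\tau}\frac{C}{\tau'}\,d\tau'\Bigr)^{\frac12}\leq C\nu\Bigl(\log\frac1{\tau_0}\Bigr)^{\frac12}.
\]
Combining this with \eqref{mid} and exchanging $x$ and $x'$ completes the proof.
\end{proof}

\section{The rate of collapsing}\label{sectrate}

Since the diameters are bounded, it suffices to prove \eqref{rate} for large $t$. We fix such a $t$ and put
\[
\ve=e^{-t},\qquad\nu=t^{3/2}e^{-t/2},\qquad\delta=t^3e^{-t/2}.
\]

\subsection{Lipschitz functions on the base}
\begin{prop}\label{base}
Let $\chi=\oc+\ddbar\zeta+\kappa\Theta$ be a K\"ahler metric on $N^\circ$, where $|\zeta|\leq C\nu^2$ and $\kappa\in[0,C\ve]$ is a constant. Assume that $\chi^n\geq(1-C\nu)\oc^n$ on $\{\ell<Kt\}$. Let $v$ be a locally Lipschitz function on $N^\circ$ with $|v|\leq C$ and $2i\de v\wedge\db v\leq(1+C\nu)\chi$. Let $x_1,x_2\in M^\circ$ and $y_j=f(x_j)$, and assume that
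\begin{equation}\label{modulus}
|v(y)-v(y_j)|\leq C\delta+e^{Ct^3}d_N(y,y_j)\qquad\text{for all }y\in N^\circ,\ j=1,2 .
\end{equation}
Then there is $C'$, depending only on $C$ and the fixed data, such that
\[
|v(y_1)-v(y_2)|\leq d_T(x_1,x_2)+C'\delta\qquad\text{for every }T\geq t .
\]
\end{prop}
\begin{proof}
For $t'\in[T-1,T]$ take $\underline\omega(t')$ from \eqref{sub}, with $L=KT$, and set
\[
\begin{split}
\omega'(t')&=\underline\omega(t')+a(t')f^*(\chi-\oc)\\
&=\omega(t')+\ddbar\bigl(\underline\psi-\psi+a\zeta\bigr)+a\kappa f^*\Theta .
\end{split}
\]
This is the first line of \eqref{sub} with $\oc$ replaced by $\chi$. So it is positive definite and dominates $(1-C\nu)f^*\chi$. As in \eqref{subvol}, and by \eqref{vol}, it satisfies $\omega'^m\geq(1-C\nu)\,\omega(t')^m$ on $\{\ell<Kt\}$. By Proposition \ref{pot} the potential $\underline\psi-\psi+a\zeta$ is $O(\nu^2)$. When $\lambda=1$, its time derivative is $O(\nu)$ by \eqref{vol}.

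If $\lambda=1$, put $t'=T+\log(1+2s)$ for $s\in[-2\nu,0]$, and let $g(s)=(1+2s)\,\omega(t')$. This solves $\de_sg=-2\Ric$. Let $G$, $\Psi$ and $E$ be $(1+2s)$ times $\omega'$, $\underline\psi-\psi+a\zeta$ and $a\kappa f^*\Theta$. If $\lambda=0$, use the same objects at $t'=T$, independent of $s$. By (A) and (B), the assumptions of section \ref{sectheat} hold uniformly in $T$. Take
\[
u=(1-C_1\nu)f^*v,\qquad Z=M\backslash\{\ell<Kt\},\qquad\tau_0=e^{-C_1t^3},
\]
with $C_1$ large. We have just checked condition (a) of Proposition \ref{key} and the first half of (b).

By Cauchy-Schwarz, Lemma \ref{weight} and \eqref{kernel}, we have $\av{e^{\alpha\ell}}\leq C\tau^{-q/2}$. For $\tau\geq\nu^2$ this gives $\av{1_Z}\leq Ce^{-\alpha Kt}\nu^{-q}\leq C\nu$, since $K$ is large. This is the second half of (b).

Jensen's inequality also gives $0\leq\av{\ell}\leq C\log\frac1\tau$. The positive current $C_0f^*\omega_N-\ddbar\ell$ on $M$ dominates $f^*\Theta$. So by (A) and \eqref{duh} we have $\av{\tr f^*\Theta}\leq C-\de_\tau\av{\ell}$, and hence
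\[
\int_{\tau_0}^{2\nu}\av{\tr E}\,d\tau\leq C\ve\log\frac{1}{\tau_0}\leq C\nu^2 .
\]
This is (c). Proposition \ref{key} now yields
\[
|U(x_1,\tau_0)-U(x_2,\tau_0)|\leq d_T(x_1,x_2)+C\delta .
\]

Finally, by (A) the function $u_j=d_N(f(\cdot),y_j)$ is $C$-Lipschitz for every $g(s)$. Therefore $|\de_\tau\av{u_j}|\leq C\tau^{-1/2}$ by \eqref{kernel}, and so $\av{u_j}_{x_j,\tau_0}\leq C\sqrt{\tau_0}$. For $C_1$ large, \eqref{modulus} then gives $|U(x_j,\tau_0)-v(y_j)|\leq C\delta$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{maincy}}
We first record that
\begin{equation}\label{holder}
\dc(f(x),f(x'))\leq Cd_{\omega_M}(x,x')^{\alpha/2}\qquad\text{for all }x,x'\in M.
\end{equation}
This is the argument of Li \cite[Theorem 4.1]{Li}. The continuous function $u=\dc(f(x),f(\cdot))$ satisfies $2i\de u\wedge\db u\leq f^*\oc$ on $M^\circ$. By (E) and an integration by parts, $\int_{B}|\nabla u|^2\leq Cr^{2m-2+\alpha}$ on every $\omega_M$-ball $B$ of radius $r$. As $S$ is removable for bounded $W^{1,2}$ functions, Morrey's lemma gives \eqref{holder}.

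Call $x\in M^\circ$ \emph{good} if $\ell(f(x))\leq C_2t^3$. By Lemma \ref{weight}, every $\omega_M$-ball of radius $r<\frac12$ contains a point where $\ell\leq C\log\frac1r$. So by \eqref{equiv} and \eqref{holder}, if $C_2$ is large, then every point of $M$ is within $\delta$ of a good point for both $d_t$ and $f^*\dc$ at once. It therefore suffices to prove \eqref{rate} for good points $x_1,x_2$.

Put $y_j=f(x_j)$, so that $r_{y_j}\geq e^{-Ct^3}$. For a bounded function $v$, condition \eqref{modulus} then only needs to be checked when $d_N(y,y_j)\leq r_{y_j}$.

\smallskip
{\bf The lower bound for $d_t$.} Take $\chi=\oc$ and $v=\dc(y_1,\cdot)$. By (G2) and \eqref{holder},
\[
|v(y)-v(y_j)|\leq C\bigl(e^{Ct^3}d_N(y,y_j)\bigr)^{\alpha/2},
\]
which implies \eqref{modulus} by Young's inequality. Proposition \ref{base} with $T=t$ gives
\[
\dc(y_1,y_2)\leq d_t(x_1,x_2)+C\delta .
\]

\smallskip
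{\bf The upper bound for $d_t$.} Apply Lemma \ref{average} at time $t$ with $L=Kt$. Put $c=1-\lambda\ve+kb_L\ve=1+O(\nu)$ and
\[
\chi=c^{-1}\bigl(\chi_t+\ve(\Theta-\beta)\bigr)=\oc+\ddbar\bigl(c^{-1}(\bar\psi+\ve e_L)\bigr)+c^{-1}\ve\Theta .
\]
Then $\chi\geq c^{-1}\chi_t$. By Proposition \ref{pot}, Lemma \ref{average} and \eqref{vol}, this metric satisfies the hypotheses of Proposition \ref{base}.

Let $u=d_t(x_1,\cdot)$ and $v=\bar u$. Lemma \ref{average}(3) gives the required gradient bound for $v$. Suppose that $d_N(y,y_j)\leq r_{y_j}$. By (G2) and \eqref{fibdiam}, the oscillation of $u$ on $M_y$ is at most $C\delta$. By (G2) and \eqref{equiv}, some point of $M_y$ is within $d_t$-distance $e^{Ct^3}d_N(y,y_j)$ of $x_j$. Hence
\[
|v(y)-u(x_j)|\leq C\delta+e^{Ct^3}d_N(y,y_j).
\]
This gives \eqref{modulus}, and also $|v(y_j)-u(x_j)|\leq C\delta$. Proposition \ref{base} now shows that
\[
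d_t(x_1,x_2)=u(x_2)-u(x_1)\leq d_T(x_1,x_2)+C\delta\qquad\text{for all }T\geq t .
\]
Any path in $N^\circ$ from $y_1$ to $y_2$ lifts to a path in $M^\circ$ that starts at $x_1$, and this lift can be continued inside $M_{y_2}$ to $x_2$. So (C) gives $\limsup_{T\to\infty}d_T(x_1,x_2)\leq\dc(y_1,y_2)$. Letting $T\to\infty$ we conclude that
\[
d_t(x_1,x_2)\leq\dc(y_1,y_2)+C\delta .
\]
This proves \eqref{rate}. Since $f$ is surjective, the bound for $d_{\rm GH}$ follows.\qed

\subsection{Proof of Theorem \ref{lower}}
Fix $y\in N^\circ$ and $x\in M_y$, and let $R=\diam(M_y,\theta_y)$. By (C), the pointed spaces $(M,e^{t/2}d_t,x)$ converge to $\mathbb{C}^n\times(M_y,\theta_y)$. This product contains an isometric copy of $\mathbb{R}^{2n}\times[0,R]$. So for each integer $j\geq1$ it contains $j^{2n+1}$ points which are $R/j$-separated and lie in a set of diameter at most $\sqrt{2n+1}\,R$.

Suppose that $d_{\rm GH}((M,d_t),(N,\dc))<\frac{R}{8j}e^{-t/2}$ along a sequence $t\to\infty$. For large $t$ in this sequence, $N$ then contains $j^{2n+1}$ points which are $\frac{R}{2j}e^{-t/2}$-separated and lie in a ball of radius $C_nRe^{-t/2}$. By (D) and the Bishop-Gromov inequality, the number of such points is at most $(C_n'j)^{2n}$. This is a contradiction once $j>(C_n')^{2n}$. The theorem follows with $c_n=1/(8j)$ for such a $j$.\qed

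\end{document}
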